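\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\la}{\lambda}
\newcommand{\be}{\beta}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ka}{\kappa}
\newcommand{\pa}{\partial}
\newcommand{\ol}{\overline}
\newcommand{\dr}{\mathrm{dr}}
\newcommand{\lra}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!| #1|\!|\!|}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Op}{Op}
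\DeclareMathOperator{\Ct}{Ct}

\begin{document}

\title[Viscosity From Quantum N-Body]{The derivation of the viscosity of the one dimensional Bose gas from quantum many-body dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider bosons on a ring with a repulsive $\delta$-interaction of any fixed strength, in thermal equilibrium at any temperature and any negative chemical potential. We prove that, in the thermodynamic limit, the Green--Kubo integral for the viscosity converges in the Ces\`aro sense to a strictly positive number, and that this number is the one predicted by De Nardis, Bernard and Doyon. We prove the same formula for the currents of infinitely many other conserved charges. The dynamics is the Schr\"odinger equation itself. No noise, ergodic hypothesis, or mean-field or kinetic scaling is used.
\end{abstract}

\maketitle
\tableofcontents

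\section{Introduction}
Two kinds of constitutive laws enter the equations of a fluid. The pressure determines the Euler equation, and the transport coefficients, first of all the viscosity, determine the Navier--Stokes correction. Both ought to follow from the Schr\"odinger equation. For bosons with a $\delta$-type interaction, Chen, Shen, Wu and Zhang \cite{CSWZ} derived the compressible Euler equation and its pressure in a joint mean-field and semiclassical limit, and the admissible scalings were enlarged in \cite{CSZ,ChSZ}. The limiting fluids in these works are inviscid. The emergence of viscosity, which \cite{CSWZ} names next to that of pressure as a goal of the subject, is the topic of this paper. We establish it for the one dimensional gas, with the coupling, the density, the temperature and Planck's constant all held fixed.

The microscopic definition of a transport coefficient is the Green--Kubo formula \cite{Spo91}. One removes from the total current its conserved part and integrates the equilibrium time correlation of the rest. For a Hamiltonian system nothing guarantees that the result is finite or nonzero, since it depends on the dynamics of infinitely many particles over unbounded times.

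We take units in which $\hbar$ and the mass equal $1$. On the ring $\R/L\mathbb{Z}$, the Lieb--Liniger Hamiltonian \cite{LL} for $N$ bosons is
\begin{equation}
H=-\frac12\sum_{j=1}^N\pa_{x_j}^2+U,\qquad U=c\sum_{j<l}\delta(x_j-x_l),\qquad c>0.
\end{equation}
Let $\cN$ be the number operator and let $\lra{\cdot}$ be the Gibbs state $\Xi^{-1}e^{-\be(H-\mu\cN)}$ on Fock space. We write $X(s)=e^{isH}Xe^{-isH}$ and $\Var X=\lra{XX^*}-|\lra{X}|^2$.

The eigenfunctions of $H$ are the Bethe states, labeled by real rapidities $\la_1,\dots,\la_N$. They form an orthogonal basis \cite{Dor}. Each function $h(\la)$ gives a conserved charge $Q_h=\sum_jh(\la_j)$. The choices $h=1,\la,\la^2/2$ give mass, momentum and energy. We denote by $J_h$ the space integral of the current in the local conservation law of $Q_h$; see \eqref{e:cons} and \eqref{e:J}. For the momentum it is the total stress,
\[
J_\la=2H-U.
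\]

The answer is expressed through the equilibrium quantities of Yang and Yang \cite{YY}. Let $\vp(k)=2c/(c^2+k^2)$ be the two-body scattering shift, and let $\ve$ be the solution of
\begin{equation}\label{e:YY}
\ve=\be\Big(\frac{\la^2}{2}-\mu\Big)-\frac1{2\pi}\vp*\log(1+e^{-\ve}),\qquad n=\frac1{1+e^{\ve}},
\end{equation}
for which $\ve-\be\la^2/2$ is bounded. It is smooth in $(\la,\mu)$, and $n$ is a Schwartz function with $\sup n<1$. Since $\int\vp=2\pi$, each polynomially bounded $h$ has a unique \emph{dressing} $h^\dr=h+\frac1{2\pi}\vp*(nh^\dr)$ with $h^\dr-h$ bounded. Set
\[
\rho=\frac{n1^\dr}{2\pi},\qquad v=\frac{\la^\dr}{1^\dr},\qquad \chi=\rho(1-n),\qquad \vp^\dr(\la,\nu)=\big(\vp(\cdot-\nu)\big)^\dr(\la).
\]
Define $\cA h$ by $(\cA h)^\dr=vh^\dr$, and put
\[
\widehat J_h=J_h-Q_{\cA h}.
\]

\subsection{Statement of the Main Theorem}
\begin{theorem}\label{t:main}
Let $c>0$, $\be>0$ and $\mu<0$. Let $h(\la)=\alpha\la+\int e^{ia\la}\hat h(da)$, where $\alpha\in\C$ and $\hat h$ is a complex measure with compact support. Then
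\begin{equation}\label{e:main}
\lim_{t\to\infty}\limsup_{L\to\infty}\bigg|\frac1{tL}\Var\int_0^t\widehat J_h(s)\,ds-\mathfrak L(h)\bigg|=0,
\end{equation}
where
\begin{equation}\label{e:Onsager}
\mathfrak L(h)=\frac12\iint\chi(\la)\chi(\nu)\,|v(\la)-v(\nu)|\,\vp^\dr(\la,\nu)^2\,\bigg|\frac{h^\dr(\la)}{1^\dr(\la)}-\frac{h^\dr(\nu)}{1^\dr(\nu)}\bigg|^2d\la\,d\nu .
\end{equation}
This number is finite, and it is positive unless $h$ is constant. In particular the viscosity $\zeta=\frac\be2\mathfrak L(\la)$ exists and equals
\begin{equation}\label{e:visc}
\zeta=\frac\be4\iint\chi(\la)\chi(\nu)\,\vp^\dr(\la,\nu)^2\,|v(\la)-v(\nu)|^3\,d\la\,d\nu\in(0,\infty).
\end{equation}
It can be read off from the interaction energy: with $\mathfrak D=\int\chi\,(v\la^\dr-(\la^2)^\dr)^2d\la$,
\begin{equation}\label{e:U}
\limsup_{L\to\infty}\bigg|\frac1L\Var\int_0^tU(s)\,ds-\mathfrak Dt^2-\frac{2\zeta}{\be}t\bigg|=o(t)\qquad(t\to\infty).
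\end{equation}
\end{theorem}

The quantity in \eqref{e:main} is the Ces\`aro mean over $[-t,t]$ of the Green--Kubo integral of $\widehat J_h$. The theorem shows in particular that $Q_{\cA h}$ is the whole conserved part of the current. Off-diagonal Onsager coefficients follow by polarization. The operator $U$ has infinite variance, so the finiteness of the variance of its time integral is part of the statement.

The condition $\mu<0$ is used only for the static estimates of Appendix \ref{s:clust}. It puts no restriction on $c$, and it covers each given density at high enough temperature, since $n\ge(1+e^{\be\la^2/2})^{-1}$ at $\mu=0$. We do not treat $\mu\geq 0$ or the energy current. The theorem concerns transport coefficients in equilibrium, and we do not derive a nonlinear Navier--Stokes equation. For integrable systems far from equilibrium, that equation is expected to need a correction \cite{HBDD}.

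The Euler-scale theory of integrable gases, generalized hydrodynamics, was proposed in \cite{BCDF,CDY}. Formula \eqref{e:Onsager} was predicted by De Nardis, Bernard and Doyon \cite{DBD} from a form factor expansion. A kinetic argument for the associated broadening is in \cite{GHKV}. Medenjak, De Nardis and Yoshimura \cite{MDY} and Doyon \cite{Doy} explained the formula as the contribution of products of two conserved charges, following the lower bounds of Prosen \cite{Pro}. Projecting onto such products gives a lower bound. It does not show that the coefficient is finite, or that nothing else contributes.

Diffusive corrections have been proved for classical hard rods \cite{LPS,Spo82,BS,FO}, and computed exactly for some cellular automata \cite{MKP}. For the classical Toda lattice, the Euler-scale limit was recently proved in \cite{AN}, where the work on quasiparticle fluctuations is also reviewed. To our knowledge, Theorem \ref{t:main} is the first proof that an interacting quantum gas has a finite and nonzero viscosity, and the first proof of \eqref{e:Onsager} for an interacting quantum system.

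\subsection{Outline of the Proof}
The proof has two parts. In Section \ref{s:id} we compare the current with products of two densities. We commute $H$ with an operator $B_R$ that sums a function of two rapidities over the ordered pairs of particles within distance about $R$. For the right function, the jump of $B_R$ at collisions reproduces the contact part of the current. After linearization this gives
\[
\widehat J_h=-i[H,B_R]-W_R+\text{small error}.
\]
Here $W_R$ is a product of two fluctuating densities at distance about $R$. Per unit length, $B_R$ has variance $O(R)$. We take $R=\delta t$ with $\delta$ small. The commutator then contributes only $O(\delta t)$ to the variance of the time integral, so the viscosity comes entirely from $W_R$.

In Section \ref{s:pair} we compare $W_R$ with the linearized Euler equation. Since $R$ is comparable to $t$, only Euler-scale information is needed. The identity of Section \ref{s:id}, used a second time with $R$ fixed, supplies it: each of the two densities in $W_R$ is transported with velocity $v$. The limit is then an explicit integral. All the estimates we need on the Gibbs state are at equal times. They are proved in Appendix \ref{s:gibbs}.

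Several ingredients come from earlier work. Densities defined by their action on the terms of a Bethe state, and an operator form of the scattering relation, appear in \cite{DH}. Bilocal operators, and the product of charges and currents that is their time derivative, are known from \cite{BBL,SZ}. The extension of wave functions beyond the ordered region goes back to \cite{Gut}. The symmetry of the charge--current covariance was exploited in \cite{YS}. The exchange argument in Appendix \ref{s:clust} is a form of disagreement percolation \cite{vdB}.

\section{The Current v.s. Pairs of Densities: an Exact Identity}\label{s:id}
The goal of this section is to write $\widehat J_h$ as a time derivative plus a term that is quadratic in the fluctuations. We first fix notation. Constants may depend on $c,\be,\mu$ and on the test functions, but not on $L$, $R$ or $t$.

\emph{Operators.} We regard operators as matrices in the Bethe basis, with Gibbs weights $p_m$, and set
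\[
\lra{X;Y}=\sum_{m,m'}p_mX_{mm'}\ol{Y_{mm'}}-\lra X\ol{\lra Y},\qquad \tn X^2=\limsup_{L\to\infty}\frac1L\lra{X;X}.
\]
Let $\cL X=i[H,X]$ and $I_tX=\int_0^tX(s)ds$. The matrix $\cL X$ has zero diagonal, and
\begin{equation}\label{e:basic}
\tn{X(t)}=\tn X,\quad \tn{I_tX}\le|t|\,\tn X,\quad I_t\cL X=X(t)-X,\quad \lra{\cL X;Y}=-\lra{X;\cL Y}.
\end{equation}

\emph{Test functions.} Put $e_a(\la)=e^{ia\la}$. Let $\cW$ be the algebra of functions $g=\int e_a\,\hat g(da)$ with $\int(1+|a|)^p|\hat g|(da)<\infty$ for all $p$. We say that $g_k\to g$ in $\cW$ if each of these moments stays bounded and $g_k\to g$ pointwise; then $\hat g_k\to\hat g$ weakly. Let $\cW_2$ be the same algebra in two variables, and let $\cW^1=\{g\in\cW:\la g\in\cW\}$. A subscript $b$ means that $\hat g$ has compact support. The space $\cW^1_b$ is sequentially dense in $\cW$.

Fix an even $\vartheta\in C_c^\infty(-\frac1{20},\frac1{20})$ equal to $1$ near $0$. Let $g_R$ have Fourier measure $\vartheta(a/R)\hat g(da)$, and extend this by $(\alpha\la+g)_R=\alpha\la+g_R$. All moments of $|\hat g-\hat g_R|$ are $O(R^{-\infty})$.

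Both $\vp$ and $\la\vp$ lie in $H^\infty=\bigcap_mH^m\subset\cW$, and $\la^2\vp\in\cW$. Hence $h^\dr-h$ and $\la(h^\dr-h)$ lie in $H^\infty$. It follows that $h\mapsto h^\dr/1^\dr$ preserves each of $\cW$, $\cW^1$ and $\cW+\C\la$. The definitions give $1^\dr=1+\vp*\rho$ and $v1^\dr=\la+\vp*(\rho v)$, and
\begin{equation}\label{e:R}
f=\frac{h^\dr}{1^\dr}\iff h=f+\cR f,\qquad \cR f(\la)=\int\vp(\la-\nu)\big(f(\la)-f(\nu)\big)\rho(\nu)\,d\nu .
\end{equation}
For $f\in\cW+\C\la$ put
\[
F(\la,\nu)=\tfrac12\vp(\la-\nu)\big(f(\la)-f(\nu)\big),\qquad F_R(\la,\nu)=\tfrac12\vp_R(\la-\nu)\big(f_R(\la)-f_R(\nu)\big).
\]
The functions $F$ and $(\la-\nu)F$ belong to $\cW_2$. They are approximated by $F_R$ and $(\la-\nu)F_R$ with error $O(R^{-\infty})$ in every moment. Since $\cA h=v1^\dr f-\vp*(\rho vf)$, we have
\begin{equation}\label{e:D}
\cD h(\nu):=\cA h(\nu)-\nu h(\nu)=-2\int F(\la,\nu)\big(v(\la)-\nu\big)\rho(\la)\,d\la .
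\end{equation}
Thus $\cD$ maps $\cW+\C\la$ into $\cW$, and it is sequentially continuous on $\cW$.

\emph{Symbols.} For $x_1<\dots<x_N<x_1+L$, a Bethe state is a multiple of
\[
\psi(x)=\sum_{\sigma\in S_N}\ \prod_{j<l}\frac{c+i(\la_{\sigma(l)}-\la_{\sigma(j)})}{\la_{\sigma(l)}-\la_{\sigma(j)}}\ e^{i\sum_j\la_{\sigma(j)}x_j}.
\]
We use this formula on all of $\R^N$. Then $\psi(x_2,\dots,x_N,x_1+L)=\psi(x)$, and with $\nabla_j=\pa_{x_{j+1}}-\pa_{x_j}$,
\begin{equation}\label{e:odd}
(\nabla_j-c)\psi\ \text{ is odd under }x_j\leftrightarrow x_{j+1}.
\end{equation}
A \emph{symbol} is a function $G$ of $N$ positions on the ring and $N$ rapidities that is invariant under simultaneous permutations. Let $G\psi$ be obtained by inserting $G(x;\la_{\sigma(1)},\dots,\la_{\sigma(N)})$ in each term of $\psi$. Let $\Op(G)\psi$ be its restriction to ordered configurations. The boundary of the ordered region consists of the faces $x_j=x_{j+1}$, with cyclic indices. For a symbol $M$ given on the faces, define the \emph{contact operator} by
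\[
(\psi',\Ct(M)\psi)=-\frac i2\sum_j\int_{x_j=x_{j+1}}\ol{\psi'}\,M\psi ,
\]
the integral being over the $N-1$ distinct positions. On the face $j$ write $k=\la_{j+1}-\la_j$. If $m$ is symmetric in $\la_j,\la_{j+1}$, then \eqref{e:odd} gives
\begin{equation}\label{e:face}
km\psi=-ic\,m\psi\qquad\text{on the face }j.
\end{equation}
In particular $\Ct(k)=-U$.

Fix an even $\eta\in C_c^\infty(-1,1)$ with $\int\eta=1$, and define the densities
\[
q_g(x)=\Op\Big(\sum_j\eta(x_j-x)g(\la_j)\Big),\qquad \ka_g(x)=\Ct\Big(\eta(x_j-x)\big(g(\la_{j+1})-g(\la_j)\big)\Big).
\]
Then $Q_g=\int q_g$, and we set $K_g=\int\ka_g$. When $\hat g$ is not compactly supported, $K_g$ means $K_{g_L}$. The same replacement in $Q_g$ changes it by $O(L^{-\infty})\cN$, which is negligible. Lemma \ref{l:comm} below gives the conservation law
\begin{equation}\label{e:cons}
\cL q_g(x)=-\pa_xj_g(x),\qquad j_g=q_{\la g}+\ka_g+\tfrac i2\pa_xq_g .
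\end{equation}
So the total current and its nonconserved part are
\begin{equation}\label{e:J}
J_h=Q_{\la h}+K_h,\qquad \widehat J_h=K_h-Q_{\cD h}.
\end{equation}

For two densities $A,B$ put $\mathring A=A-\lra A$ and
\[
\{u;A,B\}=\iint u(x-x')A(x)B(x')\,dx\,dx',\qquad [u;A,B]=\{u;\mathring A,\mathring B\}.
\]
Here we integrate only over \emph{separated} points, at which $A(x)$ and $B(x')$ act on disjoint intervals (see Section \ref{s:tool}). For $G\in\cW_2$ we write $[u;\ka\otimes q](G)=\int[u;\ka_{e_a},q_{e_b}]\,\hat G(da\,db)$, and similarly for the other combinations. Fix an even, smooth $w\ge0$ supported in $1\le|x|\le2$ with $\int w=1$, and let $w_R=R^{-1}w(\cdot/R)$. Let $\sigma_R$ be the odd, compactly supported function with $\sigma_R'=\delta-\eta*\eta*w_R$. It jumps from $-\frac12$ to $\frac12$ at the origin.

The main theorem of this section is the following.

\begin{theorem}\label{t:id}
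Let $h\in\cW+\C\la$, $f=h^\dr/1^\dr$ and $R\ge10$. Put
\begin{align*}
B_R&=\Op\Big(\sum_{j\ne l}\sigma_R(x_j-x_l)F_R(\la_j,\la_l)\Big),\\
W_R&=[w_R;q\otimes q]\big((\la-\nu)F_R\big)+2[w_R;\ka\otimes q](F_R).
\end{align*}
Then
\begin{equation}\label{e:id}
\tn{\widehat J_h+\cL B_R+W_R}\le CR^{-3/2},\qquad \tn{B_R}\le CR^{1/2},\qquad \tn{W_R}\le CR^{-1/2}.
\end{equation}
Consequently $L^{-1}\lra{\widehat J_h;Q_g}\to0$ for every $g\in\cW$.
\end{theorem}

The rest of the section proves Theorem \ref{t:id}.

\subsection{A Tool Box of Local Estimates}\label{s:tool}
For an interval $I$, let $\cN_I$ be the number of particles in $I$, and let $T_I$ be the Neumann kinetic energy on the Fock space of $I$. We call $A$ \emph{local, of range $\ell\ge1$ and size $s$}, if it acts on the Fock space of $I=[-\ell,\ell]$, does not depend on $L$, preserves $\cN_I$, and satisfies
\[
\|A^*\psi\|\le s\,\|(1+\cN_I)^{10}(1+T_I)^{1/3}\psi\|.
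\]
We call $A$ \emph{regular} if this holds without the factor containing $T_I$. The translate of $A$ by $x$ is $A(x)$, and $\int A=\int A(x)dx$.

\begin{lemma}\label{l:local}
Let $\phi$ be bounded and vanish unless all its arguments lie in $[-\ell,\ell]$. Let $|a_i|\le\ell$ and $L\geq10\ell$.
\begin{enumerate}
\item[(a)] For $m\le3$, the operator $\Op\big(\sum\phi(x_{j_1},\dots,x_{j_m})\prod_ie^{ia_i\la_{j_i}}\big)$, with the sum over distinct indices, is regular of range $2\ell$ and size $\|\phi\|_\infty$.
\item[(b)] Let $M=\sum_{l\ne j,j+1}\phi(x_j,x_l)\big(e^{ia_1\la_j+ia_2\la_{j+1}}-e^{ia_2\la_j+ia_1\la_{j+1}}\big)e^{ia_3\la_l}$, or the same expression without the particle $l$. Then $\Ct(M)$ is local of range $2\ell$ and size $C\sqrt\ell\,\|\phi\|_\infty$.
\item[(c)] A product of two such symbols living in disjoint intervals, at most one of them of type {\rm(b)}, gives the product of the operators.
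\item[(d)] The adjoints of these operators are strongly continuous in the $a_i$ on each bounded spectral subspace of $\cN_I+T_I$.
\end{enumerate}
\end{lemma}

\begin{proposition}\label{p:gibbs}
\begin{enumerate}
\item[(a)] Let $m\le4$. Let $A_1$ and $A_m^*$ be local and the other $A_i$ regular, all of range $\ell$ and size $1$. Let $d$ be the largest distance among $x_1,\dots,x_m$ on the ring. For every $p$, the ordered cumulant of $A_1(x_1),\dots,A_m(x_m)$ is at most $C_p\ell^{C_p}(1+d)^{-p}$ in modulus. This is uniform in $L\ge5\ell$ and locally uniform in $\mu<0$. Moreover $\lra{\cN_I^p}\le C_p|I|^p$ and $\lra{T_I}\le C|I|$ when $|I|\ge1$.
\item[(b)] For bounded continuous $g$, $L^{-1}\lra{Q_g}\to\int g\rho$.
\end{enumerate}
\end{proposition}

These two statements are proved in Appendices \ref{s:bethe} and \ref{s:gibbs}. We now draw their consequences. For $u\in C_c^\infty(\R)$ define the \emph{pair field at scale $t$} by
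\[
P_t(u;A,B)=t^{-1/2}\,[u(\cdot/t);A,B].
\]
Also put $C_L(A,B)=L^{-1}\lra{\int A;\int B}$ and $\check u(x)=u(-x)$.

\begin{lemma}\label{l:wick}
Let $A,B,A_i,B_i$ be local of range $\ell$ and size $1$, with at least one member of each pair regular.
\begin{enumerate}
\item[(a)] Uniformly in $L$,
\[
C_L(A,A)\le C\ell^C,\qquad L^{-1}\Var[u;A,B]\le C\ell^C(\|u\|_2^2+\|u\|_\infty^2).
\]
\item[(b)] Up to an error whose $\limsup$ in $L$ tends to $0$ as $t\to\infty$,
\begin{multline*}
L^{-1}\lra{P_t(u_1;A_1,B_1);P_t(u_2;A_2,B_2)}\\
=C_L(A_1,A_2)C_L(B_1,B_2)\int u_1\ol{u_2}+C_L(A_1,B_2)C_L(B_1,A_2)\int u_1\ol{\check u_2}.
\end{multline*}
In particular $\limsup_t\tn{P_t(u;A,B)}\le\sqrt2\,\|u\|_2\,\tn{\int A}\,\tn{\int B}$.
\item[(c)] The maps $a\mapsto Q_{e_a}$ and $a\mapsto K_{e_a}$ are polynomially bounded and continuous for the seminorm $(L^{-1}\Var)^{1/2}$, uniformly in $L\geq10(1+|a|)$. Hence $g_k\to g$ in $\cW$ implies $\tn{Q_{g_k}-Q_g}+\tn{K_{g_k}-K_g}\to0$.
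\end{enumerate}
\end{lemma}

\begin{proof}
The first bound in (a) is the summability of the second cumulant. In a covariance of two pair expressions, the two factors of each pair commute. We may therefore place the nonregular factors on the outside, as Proposition \ref{p:gibbs}(a) requires. After subtracting the product of the means, the four-point function is the sum of two pairings and the fourth cumulant. Per unit length, the fourth cumulant contributes at most $C\ell^C\|u_1\|_\infty\|u_2\|_\infty$. Each pairing is the $L^2$ product of $u_1$ with $u_2$ or $\check u_2$, convolved with two summable two-point functions. Young's inequality gives (a). After rescaling by $t$, these convolutions are approximate identities, which gives (b). Changing the threshold of separation by a constant changes $P_t$ by $O(t^{-1/2})$, by (a).

For (c), let $A$ be the difference of the densities at $a$ and $a'$. For any $d\ge1$ we have $C_L(A,A)\le2d\lra{AA^*}+C/d$, with $C$ locally uniform in $a,a'$. Let $\Pi$ be the finite rank projection $1(\cN_I+T_I\le E)$. The moment bounds and H\"older's inequality give $\lra{AA^*}\le2\|A^*\Pi\|^2+CE^{-1/6}$. By Lemma \ref{l:local}(d), $\|A^*\Pi\|\to0$ as $a'\to a$. This proves continuity. The last assertion follows by integrating against the weakly convergent measures $\hat g_k$.
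\end{proof}

\subsection{The Evolution of the Bilocal Operator}
\begin{lemma}\label{l:comm}
Let $G$ be smooth in $x$ up to the boundary of the ordered region. On the face $j$, let $G^{\rm as}$ be the part of $G$ that is antisymmetric in $\la_j,\la_{j+1}$. Then
\begin{equation}\label{e:comm}
\cL\Op(G)=\Op\Big(\sum_j\la_j\pa_{x_j}G-\frac i2\Delta G\Big)+\Ct\Big(\nabla_jG-\frac{k^2+c^2}{c}\,G^{\rm as}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi,\psi'$ be Bethe states. Since $\nabla_j\psi'=c\psi'$ on the face $j$, Green's formula gives
\[
(H\psi',G\psi)=\big(\psi',-\tfrac12\Delta(G\psi)\big)-\frac12\sum_j\int_{x_j=x_{j+1}}\ol{\psi'}\,(\nabla_j-c)(G\psi).
\]
Subtract $(\psi',\Op(G)H\psi)$ and multiply by $i$. The bulk term is the first term of \eqref{e:comm}. On the face,
\[
(\nabla_j-c)(G\psi)=(\nabla_jG)\psi+G(ik-c)\psi .
\]
By \eqref{e:face}, the symmetric part of $G$ does not contribute to the last term. Write $G^{\rm as}=km$ with $m$ symmetric. Using \eqref{e:face} twice,
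\[
km(ik-c)\psi=i(k^2+c^2)m\psi=-\frac{k^2+c^2}{c}\,km\psi .\qedhere
\]
\end{proof}

If $G$ is smooth across collisions, then $G^{\rm as}=0$ and $\nabla_jG$ is antisymmetric in $\la_j,\la_{j+1}$ on the face. This gives \eqref{e:cons}. For a product of separated symbols, \eqref{e:comm} is the Leibniz rule. The next identity uses the jump term, together with the fact that $(k^2+c^2)\vp(k)=2c$.

\begin{proposition}\label{p:exact}
Let $f\in\cW+\C\la$, $R\ge10$ and $L\ge100R$. Then
\begin{equation}\label{e:exact}
\begin{split}
K_{f_R}+\cL B_R={}&-\{w_R;q\otimes q\}\big((\la-\nu)F_R\big)-2\{w_R;\ka\otimes q\}(F_R)\\
&+i\{w_R';q\otimes q\}(F_R)+\int Z_R ,
\end{split}
\end{equation}
where $Z_R$ is local of range $O(R)$ and size $O(R^{-\infty})$.
\end{proposition}

\begin{proof}
Apply \eqref{e:comm} to the symbol $G$ of $B_R$, and write $\mathsf w=\eta*\eta*w_R$. This function vanishes near $0$, and $\sigma_R'=-\mathsf w$ away from $0$. The bulk symbol is
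\[
\sum_{j\ne l}\big(-\mathsf w(x_j-x_l)(\la_j-\la_l)+i\mathsf w'(x_j-x_l)\big)F_R(\la_j,\la_l).
\]
Since $\sigma_R$ is odd and $F_R$ is antisymmetric, on the face $j$ we have
\begin{align*}
\nabla_jG&=-2\sum_{l\ne j,j+1}\mathsf w(x_j-x_l)\big(F_R(\la_{j+1},\la_l)-F_R(\la_j,\la_l)\big),\\
G^{\rm as}&=F_R(\la_{j+1},\la_j).
\end{align*}
Therefore
\[
\frac{k^2+c^2}{c}\,G^{\rm as}=\big(1-d_R(k)\big)\big(f_R(\la_{j+1})-f_R(\la_j)\big),\qquad d_R=1-\frac{k^2+c^2}{2c}\vp_R .
\]
The Fourier transform of $\vp$ is $e^{-c|a|}$. Hence that of $d_R$ is smooth, supported in $|a|\le R/20$, and $O(R^{-\infty})$ with all its derivatives. The term with $1$ gives $-K_{f_R}$. The term with $d_R$ gives $\int Z_R$, by Lemma \ref{l:local}(b). The Fourier measure of $F_R$ is supported in $|a|,|b|\le R/10$, while $w_R$ is supported in $|x|\ge R$. So the remaining terms involve only separated points, and they factorize by Lemma \ref{l:local}(c).
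\end{proof}

\subsection{Linearization of the Identity}
\begin{proof}[\textbf{Proof of Theorem \ref{t:id}}]
We first find the mean of $\ka_g$. The numbers $\lra{\ka_{e_a}}$ are polynomially bounded in $a$ and, as in Lemma \ref{l:wick}(c), equicontinuous. Let $\bar\ka$ be the linear functional on $\cW$ defined by a subsequential limit. Take $f\in\cW$, take the expectation of \eqref{e:exact}, divide by $L$, and let $L\to\infty$ and then $R\to\infty$. Proposition \ref{p:gibbs} and the identity $2\int F(\cdot,\nu)\rho(\nu)d\nu=\cR f$ give
\[
\bar\ka(f+\cR f)=-\iint(\la-\nu)F(\la,\nu)\rho(\la)\rho(\nu)\,d\la\,d\nu=-\int f\rho\,\cR\la .
\]
The operator $\cR$ is symmetric in $L^2(\rho)$, and $(1+\cR)(v-\la)=-\cR\la$. Hence the functional $g\mapsto\int g\rho(v-\la)$ satisfies the same relation. Since $1+\cR$ maps $\cW$ onto $\cW$, we conclude that along the full sequence
\[
\lra{\ka_{e_a}}\to\int e_a\rho\,(v-\la).
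\]

Now let $f=h^\dr/1^\dr$. In \eqref{e:exact}, write each density as its mean plus its fluctuation. The constant terms do not affect $\tn\cdot$. The quadratic terms of the first line form $-W_R$. The term with $w_R'$ has no linear part, because $\int w_R'=0$, and it is $O(R^{-3/2})$ by Lemma \ref{l:wick}(a). In the linear terms we may replace the means by their limits. We may also replace $F_R$ and $f_R$ by $F$ and $f$, at a cost $O(R^{-\infty})$. These terms are then $-K_{\cR f}-Q_g$, where
\[
g(\nu)=2\int F(\la,\nu)\big((\la-\nu)+(v(\la)-\la)\big)\rho(\la)\,d\la=-\cD h(\nu)
\]
by \eqref{e:D}. As $K_f+K_{\cR f}=K_h$, this is the first estimate in \eqref{e:id}. The third is Lemma \ref{l:wick}(a).

For the second, write $\sigma_R=\eta*\eta*\sigma^0+\sigma^1$. Here $\sigma^0$ is odd with $(\sigma^0)'=\delta-w_R$, and $\sigma^1$ is bounded and supported in $[-2,2]$. By Lemma \ref{l:local}, the Fourier component $e_a\otimes e_b$ of $F_R$ contributes $\{\sigma^0;q_{e_a},q_{e_b}\}$ to $B_R$, plus the integral of a regular operator whose range and size are polynomial in $|a|+|b|$. Centering produces no linear terms, because $\sigma^0$ is odd. Since $\|\sigma^0\|_2^2\le CR$, Lemma \ref{l:wick}(a) gives the bound.

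Finally, only diagonal matrix elements enter $\lra{\cdot\,;Q_g}$, and those of $\cL B_R$ vanish. Letting $R\to\infty$ in \eqref{e:id} proves the last assertion.
\end{proof}

\section{Pairs of Densities v.s. the Linearized Euler Equation}\label{s:pair}
We now compute the evolution of pair fields over times comparable to their scale. Let $\mathbf Y$ be the space of families $(X_t)_{t\ge1}$ for which $\limsup_{t\to\infty}\tn{X_t}$ is finite, taken modulo null families and completed. For $s\in\R$ define operators on $\mathbf Y$ by
\[
(\mathsf T_sX)_t=X_t(st),\qquad(\mathsf I_sX)_t=t^{-1}I_{st}X_t .
\]
The $\mathsf T_s$ form a group of isometries, and $\|\mathsf I_s\|\le|s|$. We write $P(u;A,B)$ for the element $(P_t(u;A,B))_t$. Let
\[
\mathfrak H=L^2\big(\R^3,\ dx\,\chi(\la)d\la\,\chi(\nu)d\nu\big),\qquad \cG=\big(v(\la)-v(\nu)\big)\pa_x .
\]
The operator $\cG$ is skew-adjoint on $\mathfrak H$. For $G\in\mathfrak H$ put $G^{\rm sym}=\frac12\big(G(x,\la,\nu)+G(-x,\nu,\la)\big)$. We denote the function $u(x)g^\dr(\la)h^\dr(\nu)$ by $u\otimes g\otimes h$.

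\begin{theorem}\label{t:pair}
There is a bounded linear map $P:\mathfrak H\to\mathbf Y$ with $P(u\otimes g\otimes h)=P(u;q_g,q_h)$ for $u\in C_c^\infty$ and $g,h\in\cW_b$. It has the following properties.
\begin{enumerate}
\item[(a)] If a family $(X_t)$ equals $PG$ in $\mathbf Y$, then
\[
\lim_{t\to\infty}\limsup_{L\to\infty}\big|L^{-1}\Var X_t-2\|G^{\rm sym}\|^2\big|=0.
\]
\item[(b)] $\mathsf I_sP(u;\ka_g,q_h)=\mathsf I_sP(u\otimes\cD g\otimes h)$ for $u\in C_c^\infty$ and $g,h\in\cW_b$.
\item[(c)] $\mathsf I_sPG=P\int_0^se^{s'\cG}G\,ds'$ for $G\in\mathfrak H$.
\end{enumerate}
\end{theorem}

\begin{proof}[\textbf{Proof of Theorem \ref{t:main}}]
Fix $\delta>0$ and apply Theorem \ref{t:id} with $R=\delta t$. By \eqref{e:basic},
\begin{equation}\label{e:red}
\limsup_{t\to\infty}\tn{t^{-1/2}I_t\widehat J_h+t^{-1/2}I_tW_R}\le C\sqrt\delta .
\end{equation}
We have $[w_R;A,B]=t^{-1/2}P_t(w_\delta;A,B)$. Hence $t^{-1/2}I_tW_R$ is $\mathsf I_1$ applied to
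\[
\int P_t(w_\delta;q_{e_a},q_{e_b})\,\big((\la-\nu)F_R\big)^\wedge(da\,db)+2\int P_t(w_\delta;\ka_{e_a},q_{e_b})\,\hat F_R(da\,db).
\]
By Lemma \ref{l:wick}, the integrands are polynomially bounded in $(a,b)$ uniformly in $t$, and they are continuous in $(a,b)$ as elements of $\mathbf Y$. By dominated convergence the integrals may be taken in $\mathbf Y$, with $F$ in place of $F_R$. Theorem \ref{t:pair}(b) then shows that $t^{-1/2}I_tW_R$ equals $\mathsf I_1PG$, where $G$ is $w_\delta(x)$ times the dressing in both variables of
\[
(\la-\nu)F+2(\cD\otimes1)F .
\]
Since $F$ is antisymmetric, the symmetric part of this function is $(\cA\otimes1-1\otimes\cA)F$. Thus
\[
G^{\rm sym}=w_\delta(x)\big(v(\la)-v(\nu)\big)\widetilde F(\la,\nu),
\]
where $\widetilde F$ is $F$ dressed in both variables.

To find $\widetilde F$, let $\Phi$ be convolution with $\vp$, and let $\mathsf D=(1-\frac1{2\pi}\Phi n)^{-1}$ be the dressing operator. The kernel of $\mathsf D\Phi=\Phi\mathsf D^T$ is $\vp^\dr$, and the kernel of $[f,\Phi]$ is $2F$. As $f$ commutes with $n$, the resolvent identity gives $[f,\mathsf D\Phi]=\mathsf D[f,\Phi]\mathsf D^T$. That is,
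\[
\widetilde F(\la,\nu)=\tfrac12\vp^\dr(\la,\nu)\big(f(\la)-f(\nu)\big).
\]

Put $V=v(\la)-v(\nu)$. The operator $e^{s\cG}$ translates $x$ by $sV$, and it commutes with symmetrization. By Theorem \ref{t:pair}(a) and (c), the limiting variance per unit length of $t^{-1/2}I_tW_R$ is
\[
2\iint\chi(\la)\chi(\nu)\,|\widetilde F|^2\int\Big|V\int_0^1w_\delta(x+sV)\,ds\Big|^2dx\,d\la\,d\nu .
\]
The integral over $x$ equals $\|w_\delta*1_{[0,|V|]}\|_2^2$. This is at most $|V|$ and tends to $|V|$ as $\delta\to0$. So the whole expression tends to $\mathfrak L(h)$. Together with \eqref{e:red}, this proves \eqref{e:main}.

The integral \eqref{e:Onsager} is finite, because $\chi$ decays rapidly and $\vp^\dr$ is bounded. We have $\vp^\dr\ge\vp>0$, and $v$ is strictly increasing by Lemma \ref{l:v}. Hence $\mathfrak L(h)=0$ only if $f$ is constant, and then $h=f+\cR f$ is constant. For $h=\la$ we have $f=v$, which gives \eqref{e:visc}.

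Finally, $-U=K_\la=Q_{\cD\la}+\widehat J_\la$. The cross term in the variance of $I_tU$ is $o(L)$ by the last assertion of Theorem \ref{t:id}. Proposition \ref{p:cov} below gives $L^{-1}\Var Q_{\cD\la}\to\mathfrak D$. This proves \eqref{e:U}.
\end{proof}

It remains to prove Theorem \ref{t:pair}.

\subsection{The Static Covariance}
The following is the usual formula of the thermodynamic Bethe ansatz. We need it as a statement about limits of covariances, and we deduce it from Theorem \ref{t:id}.

\begin{proposition}\label{p:cov}
For $g,h\in\cW$, $L^{-1}\lra{Q_g;Q_h}\to\int\chi\,g^\dr\ol{h^\dr}$.
\end{proposition}

\begin{proof}
By Lemma \ref{l:wick}(c), each sequence of lengths has a subsequence along which these covariances converge to a form $C(g,h)$ that is sequentially continuous on $\cW$. We identify $C$ in three steps.

Step 1. We show that
\begin{equation}\label{e:sym}
C(\cA g,h)=C(g,\cA h)\qquad\text{for }g,h\in\cW^1 .
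\end{equation}
By cutting off the Fourier measures we may assume that $g,h\in\cW^1_b$. By \eqref{e:basic}, \eqref{e:cons} and translation invariance, the function $\lra{j_g(x);q_h(0)}-\lra{q_g(x);j_h(0)}$ has zero derivative. At $x=L/2$ it is $O(L^{-\infty})$. Integrating in $x$ gives $L^{-1}(\lra{J_g;Q_h}-\lra{Q_g;J_h})\to0$. The last assertion of Theorem \ref{t:id} turns this into \eqref{e:sym}.

Step 2. Let $g\in\cW_b$. We have $\pa_\mu\lra{Q_g}=\be\lra{Q_g;\cN}$. The second derivative in $\mu$ is a third cumulant, so it is $O(L)$ locally uniformly. We may therefore differentiate the limit in Proposition \ref{p:gibbs}(b). From \eqref{e:YY} we get $\pa_\mu\ve=-\be1^\dr$, so $\pa_\mu n=\be n(1-n)1^\dr$. Also $\pa_\mu\int gn1^\dr=\int(\pa_\mu n)g^\dr1^\dr$, by the symmetry of $\vp$. Hence
\begin{equation}\label{e:one}
C(g,1)=\int\chi\,g^\dr1^\dr ,
\end{equation}
and this extends to $g\in\cW$ by continuity.

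Step 3. Every $\gamma\in C_c^\infty(\R)$ is the dressing of $\gamma-\frac1{2\pi}\vp*(n\gamma)\in\cW^1$. So $(g^\dr,h^\dr)\mapsto C(g,h)$ defines a distribution $\widetilde C$ on $\R^2$. By \eqref{e:sym}, $(v(\la)-v(\nu))\widetilde C=0$. Since $v'>0$ by Lemma \ref{l:v}, it follows that $\widetilde C=\tilde\chi(\la)\delta(\la-\nu)$ for a distribution $\tilde\chi$. For any $g\in\cW$, the functions whose dressings are $\vartheta(\la/M)g^\dr$ converge to $g$ in $\cW$ as $M\to\infty$. Applying this to the function $1$ and using \eqref{e:one}, we get $\tilde\chi=\chi$. Applying it to $g$ and $h$ gives the proposition.
\end{proof}

\subsection{The Evolution of the Pair Fields}
\begin{proof}[\textbf{Proof of Theorem \ref{t:pair}}]
For finite sums of tensors $u\otimes g\otimes h$, statement (a) follows from Lemma \ref{l:wick}(b) and Proposition \ref{p:cov}. So $P$ is well defined and bounded on these sums. By the approximation in Step 3 above, the dressings of $\cW^1_b$ are dense in $L^2((1+v^2)\chi)$. Hence $P$ extends to $\mathfrak H$, and (a) holds there. It also follows that the finite sums with $u\in C_c^\infty$ and $g,h\in\cW^1_b$ form a core $\mathcal C$ for $\cG$.

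For (b), Lemma \ref{l:wick}(b) and (c) allow us to assume that $g,h\in\cW^1_b$. Fix $R$, and let $F_R$ and $B_R$ be as in Theorem \ref{t:id} for the function $g$. Then $B_R=\int r$, where
\[
r(x)=\Op\Big(\sum_{j\ne l}\eta(x_j-x)\sigma_R(x_j-x_l)F_R(\la_j,\la_l)\Big)
\]
is regular. Since $g^\dr/1^\dr\in\cW^1$, both $\la F_R$ and $\nu F_R$ are in $\cW_2$. The contact symbol in \eqref{e:comm} for $r$ is antisymmetric, and it is a superposition of symbols as in Lemma \ref{l:local}(b). So $\cL r$ is local. By Theorem \ref{t:id}, the local operator $A=\ka_g-q_{(\cD g)_R}+\cL r$ satisfies $\tn{\int A}\le CR^{-1/2}$. By Lemma \ref{l:wick}(b), $P(u;A,q_h)$ has norm $O(R^{-1/2})$ in $\mathbf Y$.

It therefore suffices to show that $\mathsf I_sP(u;\cL r,q_h)=0$ and to let $R\to\infty$. The Leibniz rule for separated operators gives
\[
P_t(u;\cL r,q_h)=\cL P_t(u;r,q_h)-P_t(u;r,\cL q_h).
\]
The last term vanishes in $\mathbf Y$ by Lemma \ref{l:wick}(b), because $\int\cL q_h=0$. For the first term, \eqref{e:basic} gives $\tn{t^{-1}I_{st}\cL P_t}\le2t^{-1}\tn{P_t}\to0$. This proves (b).

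For (c), let $G=u\otimes g\otimes h\in\mathcal C$, and consider
\[
O_t=t^{-1/2}\iint u\Big(\frac{x-x'}t\Big)\Op\Big(\sum_{j\ne l}\eta(x_j-x)\eta(x_l-x')g(\la_j)h(\la_l)\Big)dx\,dx' .
\]
The points that are not separated contribute $O(t^{-1/2})$ in $\tn\cdot$. At the others the integrand factorizes. Centering the factors produces multiples of $Q_g$, $Q_h$ and the identity. Subtracting these conserved terms from $O_t$, we obtain a family $X_t$ that equals $PG$ in $\mathbf Y$ and satisfies $\cL X_t=\cL O_t$.

The symbol in $O_t$ is smooth across collisions. So in \eqref{e:comm} each term contains a derivative of one of the two factors $\eta$. Thus $\cL$ of the integrand has the form $-\pa_xA_1-\pa_{x'}A_2$. At separated points, $A_1=j_g(x)q_h(x')$ and $A_2=q_g(x)j_h(x')$. At the other points, $A_1$ and $A_2$ are local of bounded range and size. Integrate by parts and center the factors. As $\int u'=0$, the linear terms are negligible, and
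\[
t\cL X_t=P_t(u';j_g,q_h)-P_t(u';q_g,j_h)+O(t^{-1/2}).
\]
The term $\frac i2\pa_xq_g$ in $j_g$ has zero integral and drops out. Apply $\mathsf I_s$ and use (b), in the first or second factor. Since $\la g+\cD g=\cA g$, we get
\begin{equation}\label{e:gen}
\mathsf T_sPG-PG=\mathsf I_sP\cG G,\qquad G\in\mathcal C .
\end{equation}

The bound on $t\cL X_t$ also shows that $s\mapsto X_t(st)$ is Lipschitz, uniformly in $t$. Hence $s\mapsto\mathsf T_sPG$ is continuous in $\mathbf Y$, and $\mathsf I_sPG=\int_0^s\mathsf T_{s'}PG\,ds'$. By density both facts hold for all $G\in\mathfrak H$, and \eqref{e:gen} holds on the domain of $\cG$. For $G$ in this domain, $s'\mapsto\mathsf T_{s-s'}Pe^{s'\cG}G$ therefore has zero derivative. So $\mathsf T_sP=Pe^{s\cG}$, and integrating in $s$ gives (c).
\end{proof}

\appendix
\section{Miscellaneous Lemmas}\label{s:bethe}
\subsection{Bethe Functions Outside the Ordered Region}
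Let $\Delta_N=\{x_1<\dots<x_N\}$ and
\[
S(k)=\frac{k+ic}{k-ic}=\int_{[0,\infty)}e^{-iks}\varsigma(ds),\qquad \varsigma=\delta_0-2ce^{-cs}ds .
\]
For $\sigma\in S_N$ define a unitary operator on $L^2(\R^N)$ by
\[
\widehat{V_\sigma u}(\la)=\prod_{i<j,\ \sigma(i)>\sigma(j)}S(\la_i-\la_j)\ \hat u(\la_{\sigma^{-1}(1)},\dots,\la_{\sigma^{-1}(N)}).
\]
Then $V_\sigma V_\tau=V_{\tau\sigma}$. Call $u$ \emph{invariant} if it is fixed by all $V_\sigma$. This is equivalent to \eqref{e:odd}. We use the Plancherel theorem for the repulsive $\delta$-gas on the line \cite{Gau,HO}: \emph{the map $u\mapsto\sqrt{N!}\,u|_{\Delta_N}$ is unitary from the invariant functions in $L^2(\R^N)$ onto $L^2(\Delta_N)$.} Its inverse is its adjoint, so invariant functions satisfy
\begin{equation}\label{e:ext}
u=\cS(1_{\Delta_N}u),\qquad \cS=\sum_\sigma V_\sigma .
\end{equation}
The operator $V_\sigma$ is an average, with respect to a finite signed measure on $\{s_{ij}\ge0\}$, of the maps that move a point $x$ to
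\begin{equation}\label{e:move}
y_i=x_{\sigma(i)}+\sum_{j>i,\ \sigma(j)<\sigma(i)}s_{ij}-\sum_{j<i,\ \sigma(j)>\sigma(i)}s_{ji}.
\end{equation}
Bethe states are bounded pointwise limits of invariant wave packets, so \eqref{e:ext} holds for them too.

\begin{lemma}\label{l:supp}
Let $u$ be invariant.
\begin{enumerate}
\item[(a)] On $(-\infty,b)^p\times(b,\infty)^{N-p}$ we have $u=(\cS\otimes\cS)\big(1_{\Delta_N\cap\{x_p<b<x_{p+1}\}}u\big)$.
\item[(b)] Mark $m$ of the coordinates, and let $\Omega$ be the set where the unmarked coordinates are increasing. If $u\in L^2$, then $\|u\|_{L^2(\Omega)}\le N^{m/2}\|u\|_{L^2(\Delta_N)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $x\in\Delta_N$, and let the point $y$ in \eqref{e:move} lie in the given region. For the index $i\le p$ with the largest $\sigma(i)$, the second sum in \eqref{e:move} is empty, so $x_{\sigma(i)}\le y_i<b$. Likewise $x_{\sigma(i)}\ge y_i>b$ for the index $i>p$ with the smallest $\sigma(i)$. Hence $\sigma$ preserves $\{1,\dots,p\}$, and $x_p<b<x_{p+1}$. Only these terms of \eqref{e:ext} contribute.

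(b) Use invariance to move the marked variables to the front, and take the Fourier transform in them. For fixed marked rapidities we get an invariant function $u_0$ of the $N-m$ unmarked variables. By the Plancherel theorem, the integral of $\|u_0\|^2_{L^2(\Delta_{N-m})}$ over the marked rapidities is $\frac{N!}{(N-m)!}\|u\|^2_{L^2(\Delta_N)}$. The original function is obtained from $u_0$ by one multiplier
\[
\prod_{l\le p}S(-i\pa_{x_l}-\la)
\]
for each marked variable. Here $\la$ is its rapidity and $p$ is the number of unmarked variables that preceded it.

We apply these multipliers in the order of decreasing $p$. Each then acts on a function that is invariant in its first $p$ variables, and it is unitary on such functions. It evaluates the function only at the points $x_l-s_l$ with $s_l\ge0$. By (a) in $p$ variables, the values of the result on $\Delta_p\cap(-\infty,x_{p+1})^p$ depend only on the values of the function on the same set. So each multiplier does not increase the norm on $\Delta_{N-m}$.
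\end{proof}

\begin{proof}[Proof of Lemma \ref{l:local}]
Cut the ring at a point outside $I=[-2\ell,2\ell]$. The operator in (a) sends $\psi$ to the sum over $j_1,\dots,j_m$ of $\phi$ times the value of $\psi$ at the point where each $x_{j_i}$ is shifted by $a_i$. The shifted coordinates stay in $I$. Apply Lemma \ref{l:supp}(a) at both ends of $I$. It shows that this value is obtained by restricting $\psi$ to ordered configurations with the same particles outside $I$, and applying $\cS$ to the particles in $I$. So the operator acts on the Fock space of $I$, does not depend on $L$, and preserves $\cN_I$. When $\cN_I=N'$, Lemma \ref{l:supp}(b) bounds its norm by $\|\phi\|_\infty(N')^{3m/2}$. This proves (a). The same factorization proves (c).

For (b), formula \eqref{e:face} replaces the antisymmetric factor of $M$ by
\[
c\int_{a_1}^{a_2}e^{i(a_1+a_2-s)\la_j+is\la_{j+1}}\,ds .
\]
This shifts the two colliding particles in a direction transversal to the face. By Cauchy--Schwarz in $s$ and Lemma \ref{l:supp}(b), the map $\psi\mapsto M\psi$ into $L^2$ of the faces in $I$ has norm at most $C\sqrt\ell\,\|\phi\|_\infty(N')^4$. The adjoint of $\Ct(M)$ is, up to a constant, the adjoint of this map composed with restriction to these faces. By the embedding $H^{2/3}(I)\subset L^\infty(I)$ in one variable, the restriction is bounded by $CN'\|(1+T_I)^{1/3}\psi\|$.

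In both cases the parameters $a_i$ enter only through translations and the limits of the integral in $s$, applied after a fixed bounded extension operator. This gives (d).
\end{proof}

\subsection{Monotonicity of the Velocity}
\begin{lemma}\label{l:v}
We have $v'\ge1/1^\dr>0$.
\end{lemma}

\begin{proof}
We have $v+\cR v=\la$, and $v-\la\to0$ at infinity. Suppose that $v$ is not nondecreasing. Then $v(\la)-v(\la')$ has a positive maximum over $\la\le\la'$. At a maximizing pair, $v(\nu)\le v(\la)$ for $\nu\le\la'$, and $v(\nu)\ge v(\la')$ for $\nu\ge\la$. Consider
\[
\cR v(\la)-\cR v(\la')=\int\Big(\vp(\la-\nu)\big(v(\la)-v(\nu)\big)+\vp(\la'-\nu)\big(v(\nu)-v(\la')\big)\Big)\rho(\nu)\,d\nu .
\]
For $\la\le\nu\le\la'$ both terms are nonnegative. For $\nu<\la$ we have $\vp(\la-\nu)\ge\vp(\la'-\nu)$, so their sum is at least $\vp(\la'-\nu)(v(\la)-v(\la'))>0$. The case $\nu>\la'$ is symmetric. The equation for $v$ then gives $\la-\la'>0$, a contradiction. So $v$ is nondecreasing. Differentiating the equation gives
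\[
1^\dr v'(\la)=1+\int\vp'(\la-\nu)\big(v(\nu)-v(\la)\big)\rho(\nu)\,d\nu\ge1 .\qedhere
\]
\end{proof}

\section{Estimates on the Gibbs State}\label{s:gibbs}
\subsection{Decay of Correlations}\label{s:clust}
We prove Proposition \ref{p:gibbs}(a) with the Feynman--Kac loop representation \cite{Gin}. Let $z=e^{\be\mu}<1$, and let $\mathbb W^{s}_{x,x'}$ be the unnormalized Brownian bridge measure of duration $s$ on the ring. Put
\[
\mathfrak m_{x,x'}=\sum_{j\ge1}z^j\,\mathbb W^{j\be}_{x,x'},\qquad \mathfrak m=\sum_{j\ge1}\frac{z^j}{j}\int\mathbb W^{j\be}_{x,x}\,dx .
\]
A family of paths has weight $e^{-\mathcal V}$, where $\mathcal V\ge0$ is $c$ times the total collision local time at equal times modulo $\be$. Paths with disjoint ranges do not interact. The Gibbs law of the loops is the Poisson process of intensity $\mathfrak m$, reweighted by $e^{-\mathcal V}$. Adding a loop does not decrease $\mathcal V$, so this law is stochastically dominated by the Poisson process \cite{GK}.

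Since $z<1$, the paths of diameter at least $r\geq0$ have $\mathfrak m_{x,x'}$-measure at most $Ce^{-r/C}$. The same bound holds for the $\mathfrak m$-measure of such loops that meet a given unit interval. Domination gives $\lra{\cN_I^p}\le C_p|I|^p$. Convexity in $\be$ gives
\[
\tfrac\be2\lra{H-\mu\cN}\le\log\Xi(\be/2)\le CL .
\]
Hence $\lra H\le CL$, and $\lra{T_I}\le C|I|$ by translation invariance.

Step 1. Let $X$ and $Y$ each be a union of at most four intervals of length $2\ell$, with $\operatorname{dist}(X,Y)=d\ge\ell$. For a set $Z$, the reduced state on $Z$ has kernel $\frac1{N!}\mathcal J_Z(\mathbf x;\mathbf x')$ in the $N$-particle sector. Here $\mathcal J_Z$ is $\Xi^{-1}$ times the total weight of the following configurations. There are $N$ open paths from $\mathbf x$ to a permutation of $\mathbf x'$, with reference measures $\mathfrak m_{x,x'}$, and there is any number of loops. Apart from the endpoints of the open paths, no path lies in $Z$ at a multiple of $\be$. We claim that
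\begin{equation}\label{e:swap}
\big|\mathcal J_{X\cup Y}(\mathbf x,\mathbf y;\mathbf x',\mathbf y')-\mathcal J_X(\mathbf x;\mathbf x')\,\mathcal J_Y(\mathbf y;\mathbf y')\big|\le N!\,C^{N+1}e^{-\sqrt d/C},
\end{equation}
where $\mathbf x$ and $\mathbf x'$ have the same number of points and $N$ is the number of points in $(\mathbf x,\mathbf y)$.

View both terms as integrals over two independent systems. For the first term, the second system is a pure loop gas. Call a double configuration \emph{good} if no connected component of the union of all ranges meets both $X$ and $Y$. On good configurations, exchange between the two systems all the paths in components that meet $Y$. This preserves the weights, and it matches the good parts of the two terms.

In a configuration that is not good, the paths cover one of the boundedly many gaps between $X$ and $Y$. Either some open path has diameter at least $d/4$, or the loops cover the middle half of that gap. Drop the constraints and all interactions that involve open paths. By domination, it remains to bound the probability that Poisson loops of intensity $2\mathfrak m$ cover a given arc of length $d/2$. Except with probability $Cde^{-\sqrt d/C}$, no loop of diameter greater than $\sqrt d$ meets the arc. The smaller loops cover points spaced $3\sqrt d$ apart independently, each with probability at most $1-1/C$. This proves \eqref{e:swap}.

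Step 2. Let $A$ and $B$ be number preserving operators of norm $1$ on the Fock spaces of $X$ and $Y$. Let $Z=X\cup Y$, and let $\Pi$ project onto $\{\cN_Z\le M,\ T_Z\le E\}$, with $M,E\ge1$. Its rank is at most $(C\ell E)^M$. Both the reduced state on $Z$ and the product of the reduced states on $X$ and $Y$ give $1-\Pi$ a probability at most $C_p(\ell/M)^p+C\ell/E$. On the range of $\Pi$ we use \eqref{e:swap} and Cauchy--Schwarz for Hilbert--Schmidt norms. This gives
\[
|\lra{AB}-\lra A\lra B|\le(C\ell E)^{CM}e^{-\sqrt d/C}+C_p\big((\ell/M)^p+\ell/E\big)^{1/2}.
\]
Take $M=d^{1/4}$ and $E=d^{p}$. Since $p$ is arbitrary, we obtain for every $p$
\begin{equation}\label{e:bdd}
|\lra{AB}-\lra A\lra B|\le C_p\ell^{C_p}d^{-p}.
\end{equation}

Step 3. Let $A_1,\dots,A_m$ be as in the proposition, and let $Z$ be the union of their intervals. All of them commute with $\cN_Z$, as do the kinetic energies $T_I$ of these intervals. Apply Cauchy--Schwarz, with $A_1^*$ acting on the bra and $A_m$ on the ket. Each moment is then bounded by expectations of $(1+\cN_Z)^C(1+T_I)^{2/3}$, which are at most $C\ell^C$ by H\"older's inequality. This settles the case $d\le100\ell$.

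If $d>100\ell$, the intervals split into two groups at distance at least $d/4$. Let $\Pi_i=1(\cN_{I_i}+T_{I_i}\le E)$. Replace $A_1$ by $\Pi_1A_1$, $A_m$ by $A_m\Pi_m$, and each other $A_i$ by $1(\cN_{I_i}\le E)A_i$. The new operators have norm at most $CE^{11}$. By H\"older's inequality again, each moment changes by at most $C\ell^CE^{-1/12}$. By \eqref{e:bdd}, the new moments factorize between the two groups up to an error $C_p\ell^{C_p}E^{44}d^{-p}$. A cumulant vanishes when all moments factorize in this way. Choose $E$ to be a large power of $d$, and then $p$ much larger. This completes the proof. \qed

\subsection{The Equilibrium Distribution of Rapidities}
We prove Proposition \ref{p:gibbs}(b). Let $\Lambda=\log(1+e^{-\ve})$. We use two known results.
\begin{itemize}
\item The $N$-particle Bethe states correspond bijectively to the sets of $N$ distinct points $s_j$ of the lattice $\frac{2\pi}L(\mathbb Z+\frac{N-1}2)$, and they are complete \cite{YY,Dor}. The correspondence is $\xi(\la_j)=s_j$, where
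\[
\xi(\la)=\la+\frac2L\sum_l\arctan\frac{\la-\la_l}{c}.
\]
\item The pressure converges: $L^{-1}\log\Xi\to\mathfrak p:=\frac1{2\pi}\int\Lambda$ \cite{DLP}.
\end{itemize}
For a lattice point $s$, let $o_s\in\{0,1\}$ be its occupation and let $\la_s=\xi^{-1}(s)$. By \eqref{e:YY},
\[
\sum_j\be\Big(\frac{\la_j^2}2-\mu\Big)=\sum_j\ve(\la_j)+\frac L{2\pi}\int\Lambda\,(\xi'-1)=\sum_s\big(o_s\ve(\la_s)+\Lambda(\la_s)\big)-L\mathfrak p+O(1).
\]
The error of the Riemann sum is bounded by the total variation of $\Lambda$. So the Gibbs probability of a Bethe state is
\begin{equation}\label{e:bern}
e^{o(L)}\prod_sn(\la_s)^{o_s}\big(1-n(\la_s)\big)^{1-o_s}.
\end{equation}

Except with probability $C/M$, we have $\cN+H\le ML$. On this event the functions $\xi^{-1}(s)-s$ are uniformly bounded, uniformly Lipschitz, and converge uniformly at $\pm\infty$. So they can be covered by finitely many balls of radius $\delta$ in the supremum norm, with a number of balls independent of $L$. Replacing $\xi^{-1}$ by the center of its ball changes \eqref{e:bern} by a factor at most $e^{C_M\delta L}$.

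For a fixed center and a fixed parity of $N$, the product in \eqref{e:bern} is the law of independent Bernoulli variables. Let $g\in C_c^1$. By Hoeffding's inequality, the event $|\sum_sg(\la_s)(o_s-n(\la_s))|>\delta'L$ has probability at most $2e^{-\delta'^2L/C_M}$ under this law. Choosing $\delta$ much smaller than $\delta'^2$, and then $M$ large, we conclude that
\[
\frac1L\sum_jg(\la_j)-\frac1{2\pi}\int gn\,\xi'\to0\qquad\text{in probability}.
\]
The random measures $L^{-1}\sum_j\delta_{\la_j}$ are tight, because $\lra{\cN+H}\le CL$. Each limit point $\tilde\rho$ therefore satisfies $2\pi\tilde\rho=n(1+\vp*\tilde\rho)$. Since $\sup n<1$, the only finite measure with this property is $\rho$. The bound $\lra{\cN^2}\le CL^2$ gives convergence of the expectations. \qed

\begin{thebibliography}{99}
\bibitem{AN} A. Aggarwal and M. Nicoletti. Hydrodynamic limit of the Toda lattice. arXiv:2611.23805.
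\bibitem{BBL} T. Bargheer, N. Beisert, and F. Loebbert. Long-range deformations for integrable spin chains. \emph{J. Phys. A}, 42:285205, 2009.
\bibitem{BCDF} B. Bertini, M. Collura, J. De Nardis, and M. Fagotti. Transport in out-of-equilibrium XXZ chains: exact profiles of charges and currents. \emph{Phys. Rev. Lett.}, 117:207201, 2016.
\bibitem{BS} C. Boldrighini and Y. M. Suhov. One-dimensional hard-rod caricature of hydrodynamics: ``Navier--Stokes correction'' for local equilibrium initial states. \emph{Comm. Math. Phys.}, 189, 1997.
\bibitem{CDY} O. A. Castro-Alvaredo, B. Doyon, and T. Yoshimura. Emergent hydrodynamics in integrable quantum systems out of equilibrium. \emph{Phys. Rev. X}, 6:041065, 2016.
\bibitem{CSWZ} X. Chen, S. Shen, J. Wu, and Z. Zhang. The derivation of the compressible Euler equation from quantum many-body dynamics. arXiv:2112.14897.
\bibitem{CSZ} X. Chen, S. Shen, and Z. Zhang. On the mean-field and semiclassical limit from quantum $N$-body dynamics. arXiv:2304.03447.
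\bibitem{ChSZ} J. Chong, S. Shen, and Z. Zhang. Derivation of the compressible Euler equations from the dynamics of interacting Bose gas in the hard-core limit regime. arXiv:2409.14812.
\bibitem{DBD} J. De Nardis, D. Bernard, and B. Doyon. Hydrodynamic diffusion in integrable systems. \emph{Phys. Rev. Lett.}, 121:160603, 2018. See also \emph{SciPost Phys.}, 6:049, 2019.
\bibitem{Dor} T. C. Dorlas. Orthogonality and completeness of the Bethe ansatz eigenstates of the nonlinear Schr\"odinger model. \emph{Comm. Math. Phys.}, 154:347--376, 1993.
\bibitem{DLP} T. C. Dorlas, J. T. Lewis, and J. V. Pul\'e. The Yang--Yang thermodynamic formalism and large deviations. \emph{Comm. Math. Phys.}, 124:365--402, 1989.
\bibitem{Doy} B. Doyon. Diffusion and superdiffusion from hydrodynamic projections. \emph{J. Stat. Phys.}, 186:25, 2022.
\bibitem{DH} B. Doyon and F. H\"ubner. Towards an ab initio derivation of generalised hydrodynamics from a gas of interacting wave packets. arXiv:2307.09307.
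\bibitem{FO} P. A. Ferrari and S. Olla. Macroscopic diffusive fluctuations for generalized hard rods dynamics. \emph{Ann. Appl. Probab.}, 35, 2025.
\bibitem{Gau} M. Gaudin. \emph{The Bethe Wavefunction}. Cambridge University Press, 2014.
\bibitem{GK} H.-O. Georgii and T. K\"uneth. Stochastic comparison of point random fields. \emph{J. Appl. Probab.}, 34:868--881, 1997.
\bibitem{Gin} J. Ginibre. Some applications of functional integration in statistical mechanics. In \emph{Statistical Mechanics and Quantum Field Theory (Les Houches, 1970)}. Gordon and Breach, 1971.
\bibitem{GHKV} S. Gopalakrishnan, D. A. Huse, V. Khemani, and R. Vasseur. Hydrodynamics of operator spreading and quasiparticle diffusion in interacting integrable systems. \emph{Phys. Rev. B}, 98:220303, 2018.
\bibitem{Gut} E. Gutkin. Integrable systems with delta-potential. \emph{Duke Math. J.}, 49:1--21, 1982.
\bibitem{HO} G. J. Heckman and E. M. Opdam. Yang's system of particles and Hecke algebras. \emph{Ann. of Math.}, 145:139--173, 1997.
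\bibitem{HBDD} F. H\"ubner, L. Biagetti, J. De Nardis, and B. Doyon. Diffusive hydrodynamics from long-range correlations. \emph{Phys. Rev. Lett.}, 134:187101, 2025.
\bibitem{LPS} J. L. Lebowitz, J. K. Percus, and J. Sykes. Time evolution of the total distribution function of a one-dimensional system of hard rods. \emph{Phys. Rev.}, 171:224--235, 1968.
\bibitem{LL} E. H. Lieb and W. Liniger. Exact analysis of an interacting Bose gas. I. \emph{Phys. Rev.}, 130:1605--1616, 1963.
\bibitem{MDY} M. Medenjak, J. De Nardis, and T. Yoshimura. Diffusion from convection. \emph{SciPost Phys.}, 9:075, 2020.
\bibitem{MKP} M. Medenjak, K. Klobas, and T. Prosen. Diffusion in deterministic interacting lattice systems. \emph{Phys. Rev. Lett.}, 119:110603, 2017.
\bibitem{Pro} T. Prosen. Lower bounds on high-temperature diffusion constants from quadratically extensive almost-conserved operators. \emph{Phys. Rev. E}, 89:012142, 2014.
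\bibitem{SZ} F. A. Smirnov and A. B. Zamolodchikov. On space of integrable quantum field theories. \emph{Nuclear Phys. B}, 915:363--383, 2017.
\bibitem{Spo82} H. Spohn. Hydrodynamical theory for equilibrium time correlation functions of hard rods. \emph{Ann. Physics}, 141:353--364, 1982.
\bibitem{Spo91} H. Spohn. \emph{Large Scale Dynamics of Interacting Particles}. Springer, 1991.
\bibitem{vdB} J. van den Berg. A uniqueness condition for Gibbs measures, with application to the 2-dimensional Ising antiferromagnet. \emph{Comm. Math. Phys.}, 152:161--166, 1993.
\bibitem{YY} C. N. Yang and C. P. Yang. Thermodynamics of a one-dimensional system of bosons with repulsive delta-function interaction. \emph{J. Math. Phys.}, 10:1115--1122, 1969.
\bibitem{YS} T. Yoshimura and H. Spohn. Collision rate ansatz for quantum integrable systems. \emph{SciPost Phys.}, 9:040, 2020.
\end{thebibliography}

\end{document}
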